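\documentclass[a4paper,11pt,DIV=14,parskip=half-,abstract=true]{scrartcl}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Cy}{\mathcal{C}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Na}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Bry}{Bry}

\title{Ends of Four-Dimensional Ricci Shrinkers without Curvature Assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the geometry of an arbitrary four-dimensional Ricci shrinker along any integral curve of $\nabla f$ that goes to infinity, removing the Type~I assumption of Bertellotti and Buzano. The associated blow-up limit is unique and smooth, and it splits a line. Either the shrinker converges to this limit along the curve, or the scalar curvature at distance $d$ is $d^{2-4/m+o(1)}$ for an integer $m\geq3$ and the curvature-normalised shrinker converges to the product of a line and the Bryant soliton. In particular, scalar curvature growth $O(d^\alpha)$ with $\alpha<2/3$ forces bounded curvature. In every dimension, each blow-up limit splits a line or is the shrinker itself.
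\end{abstract}

\section{Introduction}

This article describes gradient shrinking Ricci solitons along the integral curves of $\nabla f$ that leave every compact set. Nothing is assumed about the curvature, either globally or along the curve.

A \emph{Ricci shrinker} is a complete connected manifold $(M^n,g)$ with a function $f$ such that
\[
\Ric+\nabla^2f=\tfrac12g .
\]
We write $S$ for the scalar curvature, normalise $f$ by $S+|\nabla f|^2=f$, and fix a minimum point $p$ of $f$. Then $S\geq0$ and $|2\sqrt f-d(p,\cdot)|\leq C(n)$. Let $\psi_t$, $t<0$, be the flow of $|t|^{-1}\nabla f$ with $\psi_{-1}=\mathrm{id}$. The metrics $g(t)=|t|\psi_t^*g$ form a Ricci flow with singular time $0$. The integral curve of $\nabla f$ starting at $q$ is $\gamma(s)=\psi_t(q)$, where $t=-e^{-s}$. Following $\gamma$ to infinity therefore amounts to blowing up the flow at $(q,0)$.

Munteanu and Wang \cite{MW15,MW19}, building on Naber \cite{Na}, studied the limits along $\gamma$ for four-dimensional shrinkers with bounded scalar curvature. Bertellotti and Buzano \cite{BB} defined blow-up limits at $(q,0)$ for every shrinker, using Bamler's $\F$-convergence \cite{Ba1,Ba2} and its extension by Li and Wang \cite{LW1,LW2}. Assuming that $\gamma$ goes to infinity and that $S$ is bounded along $\gamma$, which is their Type~I condition, they proved that these limits split a line. For $n=4$ they showed that the limits are smooth and that $(M,g,\gamma(s))$ subconverges to them \cite[Theorems 1.6--1.8]{BB}. They also raised the problem of removing the Type~I condition. More recently, Li and Zhang \cite[Section 8]{LZ} obtained splitting and, for $n=4$, uniqueness of tangent flows and canonical neighbourhoods, under a global bound on $S$.

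Our first result holds in all dimensions. The quantity $e^{-s}f(\gamma(s))$ is non-increasing, and we denote its limit by $F_0(q)$.

\begin{theorem}[Dichotomy for Blow-up Limits]\label{thmA}
Let $(M^n,g,f)$ be a Ricci shrinker and $q\in M$. If $F_0(q)>0$, every blow-up limit at $(q,0)$ splits a line. If $F_0(q)=0$, every such limit is the shrinker itself.
\end{theorem}

Since $(\log f\circ\gamma)'=1-S/f$, the first case occurs if $\gamma$ goes to infinity and $S\leq Cf(\log f)^{-1-\eps}$ far out on $\gamma$. In dimension four no such condition is needed.

\begin{theorem}[Four-Dimensional Blow-up Limits]\label{thmB}
Let $(M^4,g,f)$ be a Ricci shrinker and suppose that the integral curve $\gamma$ starting at $q$ goes to infinity. Then $F_0(q)>0$, and the conjugate heat kernels based at $(q,t)$ converge as $t\nearrow0$. The blow-up limit at $(q,0)$ does not depend on the scales. It is a product $\R\times N_q$ with a smooth three-dimensional shrinker $N_q$.
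\end{theorem}

Let $\Bry$ denote the three-dimensional Bryant soliton, or a rescaling of it.

\begin{theorem}[Limits along Integral Curves]\label{thmC}
In the situation of Theorem \ref{thmB}, exactly one of the following holds, with convergence in the pointed smooth Cheeger--Gromov sense.
\begin{enumerate}
\item $S$ is bounded along $\gamma$, and $(M,g,\gamma(s_k))$ subconverges to $\R\times N_q$ for every sequence $s_k\to\infty$.
\item There is an integer $m\geq3$ such that
\[
S(\gamma(s))=d(p,\gamma(s))^{2-\frac4m+o(1)},
\]
and $(M,S(\gamma(s))g,\gamma(s))$ converges to $\R\times\Bry$, based at a tip. In this case $N_q$ is $\Sp^2\times\R$ or a $\Z_2$ quotient of it.
\end{enumerate}
\end{theorem}

Thus the Type~I condition already follows from the bound $S\leq d(p,\cdot)^{2/3-\eps}$ on a single divergent sequence in $\gamma$. There is a corresponding global statement.

\begin{cor}[Curvature Gap]\label{corD}
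A four-dimensional Ricci shrinker has unbounded curvature if and only if it has an integral curve of the second type. In that case, for some integer $m\geq3$,
\[
\limsup_{x\to\infty}\frac{\log(1+S(x))}{\log d(p,x)}=2-\frac4m .
\]
In particular, if $S=O(d(p,\cdot)^\alpha)$ for some $\alpha<2/3$, then the curvature is bounded.
\end{cor}

We do not know whether the second type occurs. By Corollary \ref{corD}, excluding it is equivalent to the open problem of showing that all four-dimensional shrinkers have bounded curvature. The exponents correspond to the rates of the degenerate neckpinches in \cite{AIK}. For $n\geq5$, we do not prove that $F_0(q)>0$ whenever $\gamma$ goes to infinity.

The main difficulty is that $q$ may drift away from the region that carries its heat kernel. This can only happen along a neck $\Sp^2\times\R^2$. On a long neck we construct a holomorphic approximation to the local extinction time. We show that either a fixed piece of the neck becomes extinct at time $0$, or this function vanishes to a finite order $m$. Its gradient then determines the scale at which the neck closes up.

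Several ideas come from earlier work. The splitting argument is the one in \cite{BB}, with an integral identity replacing the curvature assumption. Section \ref{sec3} adapts Simon's three-interval method \cite{Si} and the use of non-concentration estimates and decay orders by Sun, Wang and Xue \cite{SWX}. A related asymptotic analysis for Ricci flow is due to Bamler and Lai \cite{BL}. The iteration in Section \ref{sec4} is in the style of Neishtadt \cite{Ne}. For mean curvature flow, an analogous alternative between isolated singularities and analytic singular sets appears in \cite{MCF}.

Section \ref{sec2} collects the facts we quote and proves Theorem \ref{thmA}. Section \ref{sec3} contains the linear theory of necks, and Section \ref{sec4} treats long necks. The four-dimensional results are proved in Section \ref{sec5}. Two auxiliary lemmas are deferred to the appendix.

\section{Blow-ups at the Singular Time}\label{sec2}

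Put $\tau=-t$, $\square=\partial_t-\Delta$ and $F=\tau f\circ\psi_t$. The soliton identities read
\begin{equation}\label{F}
\partial_tF=-\tau S,\qquad|\nabla F|^2=F-\tau^2S,\qquad\nabla^2F=\tfrac12g-\tau\Ric,\qquad\square F=-\tfrac n2 .
\end{equation}
Self-similarity and the Ricci identity give
\begin{equation}\label{radial}
\langle\nabla F,\nabla(\tau S)\rangle=\tau\partial_t(\tau S),\qquad|\Rm(\cdot,\cdot)\nabla F|\leq C\tau|\nabla\Ric| .
\end{equation}
Constants $c,C>0$ may change from line to line, and $\asymp$ denotes comparability.

\subsection{Heat Kernels and Final Points}

For $z=(x,t_0)$, let $\nu^z_t$ be the conjugate heat kernel measures and put $\theta=t_0-t$. The following facts hold without curvature assumptions. The first three are from \cite{LW1,LW2}. The last is the theory of \cite{Ba1,Ba2}, carried over to shrinkers in \cite[Section 6]{LW2}; see also \cite[Section 5]{BB}.
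\begin{enumerate}
\item[(K1)] The variance of $\nu_t^z$ is at most $H_n\theta$. There is a \emph{centre} $z_t\in M$ with $\int d_t^2(z_t,\cdot)\,d\nu^z_t\leq H_n\theta$, and $\nu_t^z(d_t(z_t,\cdot)\geq r)\leq Ce^{-cr^2/\theta}$. The $W_1$-distance between two conjugate heat flows is non-decreasing in $t$.
\item[(K2)] The maximum principle holds for bounded subsolutions. If $0<u\leq1$ solves the heat equation for $t>t_1$, then $\sqrt{-\log u}$ is $\frac12(t-t_1)^{-1/2}$-Lipschitz.
\item[(K3)] The flow is noncollapsed and satisfies forward and backward pseudolocality. The Nash entropy $\Na_z(\theta)$ is bounded and non-increasing. If $\Na_z(r^2)\geq-\eps_n$, the curvature radius at $z$ is at least $\eps_nr$.
\item[(K4)] Any sequence of pointed parabolic rescalings subconverges to an $\F$-limit. The convergence is smooth on the regular part, which is connected and dense in each time slice. A point is regular if its tangent flows are Euclidean. The Nash entropies converge, and on the limit their value at $\theta=\infty$ is independent of the basepoint. A limit with constant Nash entropy is a metric soliton. For $n=4$ such a soliton is an orbifold shrinker with isolated singularities.
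\end{enumerate}
By \eqref{F}, the function $2\sqrt F$ is $1$-Lipschitz. So (K1) allows us to integrate $\square F=-n/2$, which gives
\begin{equation}\label{mean}
\int F\,d\nu_t^z=F(z)+\tfrac n2\theta,\qquad\text{and hence}\qquad\big|\sqrt{F(z_t,t)}-\sqrt{F(z)}\big|\leq C\sqrt\theta .
\end{equation}
Suppose that $t_i\nearrow0$ and that $F(x_i,t_i)$ converges. The kernels based at $(x_i,t_i)$ are tight by \eqref{mean}. As in \cite[Theorem 1.1]{BB}, they subconverge to a conjugate heat flow $(\nu_t^z)_{t<0}$. We call this limit a \emph{final point} $z$, regard it as a basepoint at time $0$, and set $F(z)=\lim F(x_i,t_i)$. Properties (K1) and \eqref{mean} and the monotonicity of the entropy pass to the limit. By a diagonal argument, (K4) applies to final points. In particular, their tangent flows are metric solitons.

\begin{lemma}[Localisation]\label{loc}
Let $|\Rm|\leq Kr^{-2}$ on $B_{t_1}(x,Rr)\times[t_1,t_2]$, with $R\geq R(K)$. Let $z$ be a basepoint at a time in $[t_2,t_1+Kr^2]$. If one of the centres $z_t$, $t\in[t_1,t_2]$, lies within $Kr$ of $x$, then all of them lie within $C(K)r$ of $x$.
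\end{lemma}

\begin{proof}
Smoothing the distance function and using Shi's estimates, we find a cut-off function $\varphi$ for the ball that equals $1$ on half of it and satisfies $|\square\varphi|\leq C(K)R^{-1}r^{-2}$. Then $\int\varphi\,d\nu_t^z$ varies by at most $C(K)/R$. For $R=R(K)$ it stays above $1/2$, and (K1) gives the claim.
\end{proof}

\subsection{Splitting Results}

\begin{lemma}[Splitting]\label{split}
Let $z_k$ be basepoints at times $-\tau_k\leq0$ such that $F(z_k)$ has a positive finite limit. If $r_k\to0$ and $\tau_k/r_k\to0$, every $\F$-limit based at $z_k$ at scale $r_k$ splits a line. The coordinate on the line is the limit $\xi$ of $u_k=(F-F(z_k))/(r_k\sqrt{F(z_k)})$.
\end{lemma}

\begin{proof}
Regular points of the limit have neighbourhoods of positive measure. So their approximations stay at bounded rescaled distance from the centres, and $u_k$ is locally bounded by \eqref{mean}. On compact subsets of the regular part we have $|\Rm|\leq Cr_k^{-2}$ and $\tau\leq\tau_k+Cr_k^2$. In the rescaled flows, \eqref{F} therefore gives
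\[
\big||\nabla u_k|^2-1\big|+|\nabla^2u_k|+|\partial_tu_k|\leq C(r_k+\tau_k/r_k)\longrightarrow0 .
\]
The limit $\xi$ has a parallel unit gradient and $\partial_t\xi=0$. The flow splits by \cite[Theorem 15.50]{Ba2}, as in \cite[Section 6.1]{BB}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Every singular time kernel at $q$ is a final point $z$ with $F(z)=F_0(q)$. If this number is positive, Lemma \ref{split} applies. If it vanishes, \eqref{mean} and the growth of $f$ give $d_t(z_t,p)\leq C\sqrt\tau$. The probability measures $\bar\nu_t$ proportional to $e^{-f\circ\psi_t}dV_t$ form a self-similar conjugate heat flow, so $d_{W_1}(\nu^z_t,\bar\nu_t)\leq C\sqrt\tau$. This distance is non-decreasing in $t$, hence zero. The pointed flow is thus invariant under rescaling.
\end{proof}

\subsection{The Four-Dimensional Case}

From now on $n=4$. Let $z$ be a final point with $F(z)>0$. Its tangent flows split a line and have isolated singularities, so they are smooth. By the classification of three-dimensional shrinkers, each is $\R^4$, $\R\times\Sp^3/\Gamma$, the cylinder
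\[
\Cy=(\Sp^2\times\R^2,\ \bar g=2\theta g_{\Sp^2}+dy^2),\qquad y=(\xi,\eta),
\]
or a $\Z_2$ quotient of $\Cy$ on which $\xi$ is defined. These models are mutually isolated, and the rescalings depend continuously on the scale. Hence $z$ has a unique tangent flow $Y_z$. We call $z$ a \emph{neck point} if $F(z)=1$ and $Y_z$ is covered by $\Cy$. On any of these models, a conjugate heat flow with variance $O(\theta)$ is the image of a Gaussian centred at a point of the flat factor.

Given $\bar x_k\to\infty$ in $M$, put $\tau_k=1/f(\bar x_k)$ and $z_k=(\psi_{-\tau_k}^{-1}(\bar x_k),-\tau_k)$. Then
\[
F(z_k)=1,\qquad S(\bar x_k)=\tau_kS(z_k).
\]
A subsequence converges to a final point $z$, and we then call $z_k\to z$ a \emph{normalised sequence}. Define
\[
\rho_k=\inf\big\{\rho\geq\sqrt{2\tau_k}\ :\ d_{W_1}(\nu^{z_k}_{-\rho^2},\nu^z_{-\rho^2})\leq\rho\big\}\longrightarrow0 .
\]
We call the sequence \emph{drifting} if $Y_z\neq\R^4$ and $\rho_k^2/\tau_k\to\infty$. Until the end of Section \ref{sec4} we assume that $M$ is orientable.

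\begin{lemma}[Normalised Sequences]\label{seq}
If $Y_z=\R^4$ or $\rho_k^2=O(\tau_k)$, then $(M,g,\bar x_k)$ subconverges to $Y_z$. If the sequence is drifting, then $z$ is a neck point, and at scale $\rho_k$ the kernels $\nu^{z_k}$ subconverge to the Gaussian centred at some $(0,\eta_0)$ with $\eta_0\neq0$. In this case
\begin{equation}\label{ent}
\liminf\Na_{z_k}(\theta_k)\geq\log(2/e)\qquad\text{whenever }\theta_k=o(\rho_k^2).
\end{equation}
\end{lemma}

\begin{proof}
If $Y_z=\R^4$, pseudolocality bounds the curvature up to time $0$ on a fixed ball around a centre of $z$. By Lemma \ref{loc}, $z_k$ lies well inside this ball, so the limit is $\R^4$.

Otherwise rescale by $\rho_k$, so that the flows converge to $Y_z$. By Lemma \ref{loc}, the centres of $z_k$ and $z$ stay at bounded distance on compact time-intervals. If $\rho_k^2=O(\tau_k)$, this includes $z_k$ itself, which proves the first claim.

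In the drifting case, $\nu^{z_k}$ subconverges to a Gaussian. By the definition of $\rho_k$, it differs from the limit of $\nu^z$. By \eqref{mean}, $\xi$ has mean zero for both. This excludes $\R\times\Sp^3/\Gamma$ and gives $\eta_0\neq0$. The only orientable quotient of $\Cy$ that can occur reverses $\eta$, so it does not fix $(0,\eta_0)$. At small scales, the Nash entropy of the limit Gaussian therefore tends to that of $\Cy$, which is $\log(2/e)$. Now \eqref{ent} follows from (K4) and monotonicity.
\end{proof}

\section{Linear Analysis on Necks}\label{sec3}

Fix a basepoint $z$ at a time $t_0\leq0$. In this section times are labelled by $s$, where $\theta=t_0-t=e^{-s}$.

\subsection{Non-Concentration}

Let $\mathcal O$ be the $O(4)$-orbit of $\theta\Rm_{\bar g}$. Let $U$ be the difference between $\theta\Rm$ and the nearest point of $\mathcal O$, and set
\[
X=(U,\ \theta^{3/2}\nabla\Rm).
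\]
The reaction term in the equation for $\theta\Rm$ vanishes on $\mathcal O$. Applying the heat operator to the nearest point projection only adds terms quadratic in $\nabla\Rm$. Hence there is $\eps_1\in(0,1)$ such that, in the barrier sense,
\begin{equation}\label{sub}
\theta\,\square|X|\leq C|X|\qquad\text{wherever }|X|\leq\eps_1 .
\end{equation}
Call $(x,s)$ \emph{good} if $|X|<\eps_0$ on the closed ball of radius $R_0\sqrt\theta$ around $x$. We take $\eps_0$ small and $R_0$ large, so that $|X|\leq\eps_1$ on half of this ball during $[s,s+3]$. This is possible by pseudolocality, local derivative estimates and uniqueness of the flow starting from a cylinder. Put $\Phi=|X|$ at good points and $\Phi=1$ elsewhere, and define
\[
E(s)=\|\Phi\|_{L^2(\nu^z_{s-1})}+\|\Phi\|_{L^2(\nu^z_s)} .
\]
Let $\Phi_s$ be the bounded solution of the heat equation that equals $\Phi$ at time $s$.

\begin{prop}[Non-Concentration]\label{nc}
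For all $x\in M$ and $s'\geq s+1$,
\begin{equation}\label{point}
\Phi(x,s')\leq C\exp\big(C(s'-s)+Ce^sd^2(x,z_{s'})\big)E(s).
\end{equation}
Consequently, there is $\Lambda_0$ such that
\begin{equation}\label{L3}
\|\Phi\|_{L^3(\nu^z_{s'})}\leq Ce^{C(s'-s)}E(s)\qquad\text{for }s'\geq s+\Lambda_0-1 .
\end{equation}
\end{prop}

\begin{proof}
We first locate the good points.

\begin{claim}\label{good}
There is $c_*>0$ such that $(x,s')$ is good whenever $s'\in[s+1,s+3]$ and $\Phi_s(x,s')\leq c_*$.
\end{claim}

\begin{proof}
By (K2), smallness of $\Phi_s$ spreads to the ball of radius $R_0\sqrt\theta$. So it suffices to show that $|X|(x,s')<\eps_0$. Since $\Phi=1$ at points that are not good, there is a good point $(x',s)$ within $C\sqrt\theta$ of a centre of $(x,s')$. By Lemma \ref{loc}, $x$ lies within $C\sqrt\theta$ of $x'$, with $C$ independent of $R_0$. Let $\varphi$ be the cut-off function from that lemma for $B(x',R_0\sqrt\theta/2)$. The maximum principle on this ball and \eqref{sub} give
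\[
|X|\leq C(\Phi_s+1-\varphi+R_0^{-1}).
\]
At $(x,s')$ this is less than $\eps_0$ if $R_0$ is large and $c_*$ is small.
\end{proof}

On the set $\{\Phi_s<c_*\}$, for $s'\in[s+1,s+3]$, consider
\[
\big(e^{-C(s'-s-1)}|X|-\Phi_{s+1}-c_*^{-1}\Phi_s\big)_+ .
\]
Extended by zero, this is a bounded subsolution that vanishes initially, so it vanishes. Thus $\Phi\leq C(\Phi_s+\Phi_{s+1})$ on $M\times[s+1,s+3]$. Iterating, we get
\[
\Phi(\cdot,s')\leq Ce^{C(s'-s)}(\Phi_{s-1}+\Phi_s)\qquad\text{for }s'\geq s+1 .
\]
Let $\nu^x$ be the kernel of $(x,s')$ at time $s$. For every Borel set $A$, (K2) gives $\nu^x(A)\leq\exp(Ce^sd^2(x,x'))\,\nu^{x'}(A)^{3/4}$. Applying this to the superlevel sets of $\Phi$ and using Chebyshev's inequality, we obtain
\[
\Phi_s(x,s')\leq C\exp(Ce^sd^2(x,x'))\,\|\Phi\|_{L^2(\nu^{x'})} .
\]
By the reproduction formula, there is $x'$ within $Ce^{-s'/2}$ of $z_{s'}$ for which the last norm is at most $2E(s)$. The same argument applies to $\Phi_{s-1}$, and \eqref{point} follows. Together with (K1) it gives \eqref{L3}.
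\end{proof}

\subsection{Growth Rates}

On $\Cy$ put $\hat y=y/\sqrt\theta$. Under the metric variation $2\theta a(\hat y)g_{\Sp^2}$, the spherical, mixed and scalar curvatures, multiplied by $\theta$, vary respectively by
\begin{equation}\label{var}
-\tfrac12a,\qquad-\tfrac12\nabla^2_{\hat y}a,\qquad-a-2\Delta_{\hat y}a .
\end{equation}
For a sequence of basepoints $z_k$, we write $X_k$ and $E_k$ for the associated quantities.

\begin{lemma}[Linearisation]\label{lin}
Suppose that $E_k(s_k)\leq\eps_k\to0$, and rescale so that $s_k=0$. Along a subsequence, the flows converge for $s>1$ to a quotient of $\Cy$, and $X_k/\eps_k$ converges smoothly. The lift $\dot X$ of its limit to $\Cy$ has the following properties, with norms taken in the Gaussian $L^2$-space.
\begin{enumerate}
\item $E_k(s)/\eps_k\to\|\dot X(s-1)\|+\|\dot X(s)\|$ for $s\geq\Lambda_0$.
\item There is an orthogonal expansion $\dot X=\sum e^{\alpha s}\dot X_\alpha$, with rates $\alpha\in\{1,\frac12,0,-\frac12,\dots\}$.
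\item For $\alpha\geq0$, the mode $\dot X_\alpha$ comes from a variation $2\theta ag_{\Sp^2}$, where $a$ is zero or a Hermite polynomial of degree $2-2\alpha$.
\end{enumerate}
\end{lemma}

\begin{proof}
The convergence follows from \eqref{point}, noncollapsing and interior estimates. Point 1 follows from \eqref{L3}.

Write $\dot X=(\dot U,\nabla\dot U+B)$, where $B$ is a one-form with values tangent to $\mathcal O$. Let $V$ and $H$ be the spherical and flat planes, and let $J$ be the generator of the rotations of $V$. The linearised equations for $\Rm$ and $\nabla\Rm$ decouple. Both $\dot U$ and $B$ solve equations of the form
\[
\partial_s=\Delta-\tfrac12\hat y\cdot\nabla+\mathcal A,
\]
where $\mathcal A$ is parallel and symmetric.

For $\dot U$, the operator $\mathcal A$ is the linearisation of $2(\mathcal R^2+\mathcal R^\#)-\mathcal R$. We decompose $\Lambda^2=\Lambda^2V\oplus(V\otimes H)\oplus\Lambda^2H$. Then $\mathcal A$ equals $1$ on the $\Lambda^2V$ block and $0$ on the block pairing $\Lambda^2V$ with $\Lambda^2H$. On the $V\otimes H$ block it is $\dot U\mapsto J\dot UJ^T-\dot U$, and on the remaining normal blocks it is $-1$. For $B$ we have $\mathcal A=-\frac12+J\otimes J$.

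The Laplacian on tensors over $\Sp^2(\sqrt2)$ and the Ornstein--Uhlenbeck operator both have spectrum in $-\frac12\mathbb N_0$. This proves Point 2.

The components on which $\mathcal A\geq0$ are invariant under rotations of $V$, so they are functions on $\Sp^2$. Hence every mode with $\alpha\geq0$ is $SO(3)$-invariant, except possibly for a first spherical harmonic in the $\Lambda^2V$ block. By Lemma \ref{cartan}, at each time and on each compact set, $\dot X$ comes from a variation of the metric. The $\Lambda^2V$ block is then the variation of the Gauss curvature of the spheres, which is orthogonal to the first harmonics. So the exception does not occur.

By averaging, the invariant part of $\dot X$ comes from an invariant variation. This is the sum of some $2\theta ag_{\Sp^2}$ and a variation of $dy^2$. The latter only affects the $\Lambda^2H$ block of $\dot U$, whose rates are negative. Point 3 now follows from \eqref{var}.
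\end{proof}

\begin{lemma}[Persistence of Growth]\label{three}
For $\alpha\notin\frac12\Z$ and every sufficiently large $\Lambda$, there is $\eps_\alpha>0$ with the following property. If $0<E(s)\leq\eps_\alpha$ and
\begin{equation}\label{grow}
E(s+\Lambda)\geq e^{\alpha\Lambda}E(s),
\end{equation}
then \eqref{grow} also holds with $s+\Lambda$ in place of $s$.
\end{lemma}

\begin{proof}
Take counterexamples with $s=0$ and $E_k(0)\to0$, and apply Lemma \ref{lin} with $\eps_k=e^{-\alpha\Lambda}E_k(\Lambda)$. The limit $G(s)$ of $e^{-\alpha s}E_k(s)/\eps_k$ satisfies $G(\Lambda)=1$, $G(2\Lambda)\leq1$ and $G(\Lambda_0)\leq C$, with $C$ independent of $\Lambda$. Separating the rates above and below $\alpha$ gives
\[
G(\Lambda)\leq Ce^{-c\Lambda}\big(G(\Lambda_0)+G(2\Lambda)\big).
\]
This is a contradiction for large $\Lambda$.
\end{proof}

For each $\alpha$ we fix such a $\Lambda=\Lambda_\alpha\geq\Lambda_0$, with $\Lambda_{-\alpha}=\Lambda_\alpha$. We say that $E$ \emph{grows at rate $\alpha$} at $s$ if $E(s)>0$ and \eqref{grow} holds. A neck point is \emph{fast} if $E(s)=O(e^{-s/4})$, and \emph{slow} otherwise.

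\begin{prop}[Slow Neck Points]\label{slow}
At a slow neck point, $E(s+1)/E(s)\to1$. Along every sequence $s_k\to\infty$, the tensors $X/E(s_k)$ subconverge, for all times, to the mode $a=c_2(\hat\eta^2-2)$ with $c_2>0$.
\end{prop}

\begin{proof}
We have $E\to0$, so by Lemma \ref{three} it never grows at rate $\frac14$ at late times. Since $z$ is slow, it grows at rate $-\frac14$ along an arithmetic progression. With \eqref{L3}, this gives $E(s')\leq Ce^{|s'-s|/4}E(s)$ for all large $s,s'$. The limits are thus non-zero, are defined for all times, and contain only the rate $0$. Hence $E(s+1)/E(s)\to1$ and $\sqrt\tau=o(E^2)$. By \eqref{radial}, the variation of $S$ does not depend on $\xi$. So $a=c_2(\hat\eta^2-2)$, where $|c_2|>0$ is fixed by the normalisation.

It remains to find the sign. At a good point choose an eigenframe of $\tau\Ric$. Denote the two large eigenvalues by $\frac12+\mu_1$ and $\frac12+\mu_2$, and the sum of the other two by $Z$. Let $K_{ij}$ be $\tau$ times the sectional curvatures, so that $Z=\sum_{i\leq2<j}K_{ij}+2K_{34}$. As $Z$ is a smooth concave function of $\Ric$, the equation for $\Ric$ gives
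\begin{equation}\label{Zeq}
\tau\square Z\geq2\sum_{i\leq2<j}K_{ij}\mu_i-2(1-Z)K_{34} .
\end{equation}
Where $F\geq\frac12$, \eqref{radial} shows that $\nabla F$ makes an angle $O(\sqrt\tau)$ with the plane $e_3\wedge e_4$, and that $K_{34}=O(\sqrt\tau)$. The set $\{F<\frac12\}$ has measure $O(\tau)$ by \eqref{mean}. By \eqref{var}, the first term on the right of \eqref{Zeq}, divided by $E^2$, converges to $2c_2a+4c_2^2$. The Gaussian mean of this limit is $4c_2^2$.

On $[s,s+1]$, multiply $Z$ by a smooth function of $\Phi_{s-1}$ that equals $1$ below $c_*/2$ and $0$ above $c_*$. By Claim \ref{good}, the product is supported in the good set. By (K2), the cut-off errors are bounded. They are supported in $\{\Phi_{s-1}\geq c_*/2\}$, which has measure $O(E^3)$ by \eqref{L3}. Hence $I(s)=\int_{\mathrm{good}}Z\,d\nu_s^z$ satisfies
\[
I(s+1)-I(s)\geq(4c_2^2-o(1))E(s)^2>0 .
\]
Since $I\to0$, it is negative for large $s$. Finally $I/E\to-2c_2$ by \eqref{var}, so $c_2>0$.
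\end{proof}

\subsection{The End of a Neck}

\begin{prop}[Limit at the Exit Scale]\label{exit}
Let $z_k\to z$ be drifting and let $\alpha>0$, $\alpha\notin\frac12\Z$. Suppose that $e^{-s_k}=O(\rho_k^2)$, that $E_k(s_k)\to0$, and that $E_k$ grows at rate $\alpha$ at $s_k$. Put $D_k(\alpha)=e^{s_k}E_k(s_k)^{-1/\alpha}$ and assume that $\tau_k^2D_k(\alpha)\to0$.

Then $S(z_k)\leq CD_k(\alpha)$, and $(M,S(\bar x_k)g,\bar x_k)$ subconverges to $\Cy$ or $\R\times\Bry$. If it converges to $\R\times\Bry$ and $\alpha'\in(\frac12,1)$, then $S(z_k)\geq cD_k(\alpha')$, and $E_k$ does not grow at rate $\alpha'$ at $s_k+j\Lambda_{\alpha'}$ for any fixed $j\geq0$ and large $k$.
\end{prop}

\begin{proof}
Let $s_k^*$ be the first time of the form $s_k+j\Lambda_\alpha$ at which $E_k>\eps_\alpha$. Lemma \ref{three} gives $e^{s_k^*}\leq CD_k(\alpha)$, and \eqref{L3} gives $s_k^*-s_k\to\infty$. Rescale so that $s_k^*=0$, move $z_k$ to time $t=0$, and take an $\F$-limit $\X$. It splits a line by Lemma \ref{split}. By \eqref{ent} and (K4), its Nash entropy is at least $\log(2/e)$ at all points and scales. By \eqref{point},
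\begin{equation}\label{decay}
|X|=O(e^{\alpha s})\quad\text{as }s\to-\infty,\text{ at distance }O(\sqrt\theta)\text{ from the centres.}
\end{equation}

\begin{claim}
For $t<0$, $\X$ is the product of a line and a three-dimensional $\kappa$-solution.
\end{claim}

\begin{proof}
Let $\Y$ be a limit of $\X$ based at points whose times tend to some $t'<0$. It is again an $\F$-limit as in (K4), it splits a line, and it satisfies the same entropy bound. Suppose that its tangent flow at the basepoint is not Euclidean. Non-trivial quotients have density at most $\frac12<\frac2e$, so this tangent flow is $\Cy$ or $\R\times\Sp^3$. In the first case the entropy is constant, so $\Y=\Cy$. In the second case, the slices just before $t'$ are products of a line with almost round spheres, because their regular parts are connected. In both cases $\inf_{\Y_t}S\to\infty$ as $t\nearrow t'$.

A singular point of $\X_{t'}$ would therefore force $\inf_{\X_t}S\to\infty$. This is impossible, since $\X_{t'}$ has regular points. Hence $\X_t=\R\times N_t$ is smooth and complete. Balls of fixed radius around a curve then sweep out compact sets over compact time-intervals. So Chen's localised maximum principle \cite[Corollary 2.4]{Ch} applies, and $N_t$ has nonnegative sectional curvature.

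Suppose that the curvature tends to infinity at points whose times tend to $t'<0$. By (K3), the corresponding $\Y$ is as above. For $t$ slightly less than $t'$, the manifold $N_t$ is thus an almost round sphere, or contains arbitrarily long necks, of radius $O(\sqrt{t'-t})$. In either case every unit ball has volume $O(t'-t)$. For necks this follows from the coarea formula, since by the Sharafutdinov retraction the level sets of the Busemann function have non-decreasing area. Letting $t\nearrow t'$ contradicts smoothness. So the curvature is bounded on compact time-intervals. The flow is noncollapsed, and it is not flat by \eqref{decay}.
\end{proof}

By \cite{Br,BDS}, \eqref{decay} and the entropy bound, $N_t$ is the cylinder, the Bryant soliton or Perelman's oval. On the oval there is a fixed point near which the spheres of symmetry, at signed distance $\ell=O(\sqrt\theta)$, have squared radius
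\[
2\theta-\frac{\ell^2-2\theta}{2\log\theta}+o\Big(\frac\theta{\log\theta}\Big);
\]
see \cite{ABDS}. By Lemma \ref{loc} and (K1), this point stays within $O(\sqrt\theta)$ of the centres. This contradicts \eqref{decay}.

A cylinder that becomes extinct at $t=0$ would contradict $E_k(s_k^*)>\eps_\alpha$. So the limit has bounded curvature up to $t=0$. Pseudolocality and Lemma \ref{loc} now give smooth convergence at $z_k$ itself. In the original scale, $S(z_k)\asymp e^{s_k^*}$.

On the necks of $\Bry$ we have $|\nabla S|\geq cS^2$, so \eqref{decay} fails for every exponent $\alpha'>\frac12$. By Lemma \ref{three}, in the Bryant case $E_k$ cannot grow at rate $\alpha'$ at any time $s_k+j\Lambda_{\alpha'}\leq s_k^*-C$. With \eqref{L3}, this gives $\eps_\alpha\leq Ce^{\alpha'(s_k^*-s_k)}E_k(s_k)$, which is the lower bound.
\end{proof}

\begin{cor}[Sequences at Slow Neck Points]\label{slowseq}
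If $z_k\to z$ is drifting and $z$ is slow, then $S(\bar x_k)\leq Cf(\bar x_k)^{1/3}$ and $(M,S(\bar x_k)g,\bar x_k)$ subconverges to $\Cy$.
\end{cor}

\begin{proof}
Work at scale $\rho_k$ and put $\eps_k=E(-2\log\rho_k)+\tau_k/\rho_k^2$, where $E$ refers to $z$. At good points, moving the base time from $0$ to $-\tau_k$ changes $X$ by $O(\tau_k/\rho_k^2)$. So \eqref{point} gives $E_k\leq C\eps_k$ at this scale. By Proposition \ref{slow}, the limit of $X_k/\eps_k$ comes from the variation
\[
\theta a=b_2(\eta^2-2\theta)+b_0,
\]
where $b_0,b_2\geq0$ are not both zero. Expand around the centre $(0,\eta_0)$ from Lemma \ref{seq}. The mode of rate $1$ has coefficient $b_2\eta_0^2+b_0>0$. So $E_k$ grows at rate $\frac34$ after a bounded time, and there
\[
D_k(\tfrac34)\leq C\rho_k^{-2}(\tau_k/\rho_k^2)^{-4/3}\leq C\tau_k^{-4/3}.
\]
Now apply Proposition \ref{exit}, with $\alpha=\alpha'=\frac34$.
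\end{proof}

\section{Long Necks}\label{sec4}

Let $z$ be a fast neck point, and write $\tau=e^{-s}$ and $\sigma=\sqrt\tau$. Apply \eqref{point} with $s'=(1+c)s$ for a small $c$. This gives $\delta\in(0,\frac1{100})$ such that, with $\lambda=e^{\delta s}$ and for large $s$,
\begin{equation}\label{long}
\Phi\leq\lambda^{-1}\quad\text{within distance }\lambda^6\sigma\text{ of }z_s .
\end{equation}
We set $\varrho=\lambda^3\sigma$ and $r=\lambda^5\sigma$, adding a subscript $s$ where needed. We are free to measure lengths in a smaller unit. This shifts $s$ by a constant, preserves \eqref{long}, and affects only the constants in our conclusions.

\subsection{Holomorphic Charts}

A \emph{chart} is a time-dependent local diffeomorphism $\Psi\colon\Sp^2\times O\to M$, with $O\subseteq\R^2$ open, whose local inverses solve the harmonic map heat flow into $\Cy$. Then $\Psi^*g=\bar g+h$ solves the Ricci--DeTurck flow. In $\bar g$-orthonormal components, this is a quasilinear parabolic system
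\begin{equation}\label{DT}
\partial_sh=\mathcal F(h,\sigma\nabla_yh,\sigma^2\nabla_y^2h).
\end{equation}
Here $\mathcal F$ is a differential operator along $\Sp^2$ that is independent of $y$ and $s$ and analytic near $0$. Its linearisation is $\mathcal L+\sigma^2\Delta_y$, where $\mathcal L=\Delta+2\Rm$ acts over $\Sp^2(\sqrt2)$.

The curvature term of $\mathcal L$ is $1$ on multiples of $g_{\Sp^2}$, $-1$ on trace-free tensors on $\Sp^2$, and $0$ on the other components. So $\mathcal L$ has a simple eigenvalue $1$ and a six-dimensional kernel, and the rest of its spectrum lies in $(-\infty,-\frac12]$. The seven non-decaying modes span the tangent space of the family
\[
\bar g+e(a,w)=2\tau(1+a)\phi^*g_{\Sp^2}+G .
\]
Here $w\in\R^6$ parametrises a M\"obius transformation $\phi$ modulo rotations and a constant metric $G$ on $\R^2$. The identity map from such a metric to $\bar g$ is harmonic. The family therefore solves \eqref{DT} when $\partial_sa=a$ and $\partial_sw=0$.

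For each $y$, write $h=e(a,w)+v$, with $v$ in the negative spectral subspace of $\mathcal L$. Then \eqref{DT} becomes
\begin{equation}\label{sys}
\partial_sa=a+Q_a,\qquad\partial_sw=Q_w,\qquad\partial_sv=\mathcal Lv+Q_v .
\end{equation}
The term $Q=Q[h]$ is analytic. It vanishes when $v$, $\nabla_yh$ and $\nabla_y^2h$ vanish, and its derivative in $v$ vanishes at the origin.

For fixed $y$, let $\|\cdot\|_s$ be the parabolic $C^{2,1/2}$-norm on $\Sp^2\times[s-1,s]$. For $Q$ it denotes the $C^{0,1/2}$-norm. Suppose that $h$ and $h'$ are holomorphic in $y$, with norm at most $\eps$, on the complex ball $B$ of radius $\sigma/\omega$ around $y$, where $\omega\leq1$. Then Taylor's formula and the Cauchy estimates give, at $y$,
\begin{equation}\label{Q}
\begin{aligned}
\|Q[h]\|_s&\leq C\eps(\|v\|_s+\omega),\\
\|Q[h]-Q[h']\|_s&\leq C\eps\|v-v'\|_s+C(\omega+\|v\|_s+\|v'\|_s)\sup\nolimits_B\|h-h'\|_s .
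\end{aligned}
\end{equation}
We fix $\eps$ so small that the terms $C\eps$ can be absorbed in the Schauder estimates for \eqref{sys}. With the constant $\beta$ of Lemma \ref{step}, consider the double cones
\[
\Omega(y_0,\ell)=\{y\in\mathbb C^2:|\operatorname{Re}y-y_0|+\beta^{-1}|\operatorname{Im}y|<\ell\}.
\]
Fix a large integer $s_0$. The rescalings at $z$ converge to $Y_z$. By Lemma \ref{step}, after choosing a small unit of length, there is a chart centred at $z_{s_0}$ for which $h$ is holomorphic on $\Omega(0,2)$ and $\|h\|_{s_0}\leq\lambda_{s_0}^{-1}$. Put $\Omega_{s_0}=\Omega(0,1)$.

\begin{lemma}[Continuation]\label{cont}
There is $c_1>0$ with the following property. Choose double cones $\Omega_{s_0+1},\Omega_{s_0+2},\dots$ successively, such that $\Omega_s$ contains the $2\varrho_s$-neighbourhood of $\Omega_{s+1}$ and $|a(\cdot,s)|\leq c_1$ on $\Omega_{s+1}$. Then at each step the chart continues holomorphically up to time $s+1$ at the points of $\Omega_s$ at distance at least $\varrho_s/2$ from the boundary. There it satisfies
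\begin{equation}\label{apriori}
\|h\|\leq\eps,\qquad\|v\|+\|Q\|\leq C\lambda^{-1},\qquad1/S=\tau\big(1+a+O(\lambda^{-1})\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\eps'$ be given by Lemma \ref{step}, and assume inductively that $\|h\|_s\leq\eps'$ on $\Omega_s$. That lemma continues the chart with $\|h\|_{s+1}\leq\eps$, at the cost of a margin $O(\sigma)$. At the points in question, \eqref{Q} holds with $\omega=C\lambda_j^{-1}$ on every interval $[j-1,j]$ with $s_0<j\leq s+1$. Duhamel's formula gives
\[
\|v\|_j\leq Ce^{-(j-s_0)/4}\lambda_{s_0}^{-1}+C\eps\sum_{s_0<i\leq j}e^{-(j-i)/4}\big(\|v\|_i+\lambda_i^{-1}\big).
\]
Hence $\lambda_j\|v\|_j\leq C$, and \eqref{apriori} follows. Integrating \eqref{sys} gives $|w|\leq C\lambda_{s_0}^{-1}$, and $|a|\leq C(c_1+\lambda^{-1})$ on $\Omega_{s+1}\times[s,s+1]$. For small $c_1$ and large $s_0$, we obtain $\|h\|_{s+1}\leq\eps'$ on $\Omega_{s+1}$.
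\end{proof}

\subsection{The Local Extinction Time}

Let $\Omega_s'$ be the set of points of $\Omega_s$ at distance more than $\varrho_s$ from the boundary.

\begin{prop}[Almost Conserved Extinction Time]\label{T}
There are holomorphic functions $T_s$ on $\Omega_s'$, real at real points, such that
\begin{align}
|a(\cdot,s)-e^sT_s|&\leq C\lambda^{-1},\label{T1}\\
|T_{s+1}(y)-T_s(y)|&\leq C\lambda^{-1}\sup\nolimits_{B(y,\varrho_s)}|T_s|+C2^{-\lambda}\qquad\text{for }y\in\Omega_{s+1}',\label{T2}
\end{align}
where $\lambda=\lambda_s$.
\end{prop}

\begin{proof}
Fix $s$. For holomorphic families $h'=e(a',w')+v'$ on $[s,\infty)$ or on $[s,s+1]$, we use at each $y$ the norm
\[
[h']=\sup_{j}\big(\|(a',w')\|_j+e^{(j-s)/4}\|v'\|_j\big).
\]
On $[s,\infty)$, let $\mathcal Th'$ be the solution of \eqref{sys} with $Q[h']$ as a given forcing term. We require that its $(w,v)$-components agree with those of the chart at time $s$, and we take $-\int_{s'}^\infty e^{s'-u}Q_a[h'](u)\,du$ as its $a$-component at time $s'$.

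Apply \eqref{Q} on balls of radius $\lambda\sigma_s$, for which $\omega=\lambda^{-1}e^{-(j-s)/2}$ at time $j$. Put $h_0=e(0,w(\cdot,s))$. For a large constant $K$, the operator $\mathcal T$ preserves the bound $[h'-h_0]\leq K/\lambda$, at the cost of a margin $\lambda\sigma_s$. Under this bound,
\begin{equation}\label{contr}
[\mathcal Th'-\mathcal Th''](y)\leq\tfrac12\sup\nolimits_{B(y,\lambda\sigma_s)}[h'-h''].
\end{equation}
Let $\tilde h=\mathcal T^{\lceil\lambda\rceil}h_0$. It costs a margin $2\lambda^2\sigma_s\ll\varrho_s$, and it solves \eqref{sys} up to an error $C2^{-\lambda}e^{-(j-s)/4}$ at time $j$. Define
\[
T_s=e^{-s}(a-\tilde a)(\cdot,s).
\]
Since $|\tilde a|\leq K/\lambda$, this satisfies \eqref{T1}.

Iterating \eqref{contr} $\lceil\lambda\rceil$ times also gives stability. Two such approximate solutions differ at $y$ by at most $C2^{-\lambda}$ plus $C$ times the supremum over $B(y,2\lambda^2\sigma_s)$ of the difference of their data. On a half-line, with $a\to0$, the data are the initial values of $(w,v)$. On a unit interval, where we solve forwards for all components, they are the initial values of $(a,w,v)$.

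Put $\Theta=e^s\sup_{B(y,\varrho_s)}|T_s|$. On $[s,s+1]$, the data of $h$ and $\tilde h$ differ only in $a$, by $e^sT_s$. So $[h-\tilde h]\leq C(\Theta+2^{-\lambda})$ on $B(y,\varrho_s/2)$. Insert this in \eqref{Q} and use that $v=\tilde v$ initially. On $B(y,\varrho_s/4)$ we obtain
\[
\|v-\tilde v\|_{s+1}+\|Q[h]-Q[\tilde h]\|_{s+1}\leq C(\lambda^{-1}\Theta+2^{-\lambda}).
\]
At time $s+1$, the same bound therefore holds for $w-\tilde w$ and for $a-\tilde a-e^{s+1}T_s$. Stability on $[s+1,\infty)$ gives this bound for the difference between $\tilde h$ and the approximate solution that defines $T_{s+1}$. This proves \eqref{T2}.
\end{proof}

Let $y_s\in\R^2$ be the coordinate of the centre $z_s$. By Lemma \ref{loc}, it can be chosen with $|y_{s+1}-y_s|\leq C\sigma_s$. In particular $|y_s|\leq C\sigma_{s_0}$. Put $\vartheta=r_{s+1}/r_s=e^{5\delta-1/2}$.

\begin{prop}[Order of a Fast Neck Point]\label{order}
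The chart can be continued for all $s$ in such a way that one of the following holds.
\begin{enumerate}
\item All $\Omega_s$ contain $\Omega(0,\frac12)$, and $|a|\leq C\lambda^{-1}$ there.
\item For large $s$ we have $\Omega_s=\Omega(y_s,10r_s/\beta)$ and $|a|\leq\lambda^{-c}$. There are an integer $m\geq3$ and numbers $A_s=r_s^{m+o(1)}\leq\tau\lambda^{-c}$ with the following property. Along every sequence $s\to\infty$, the functions $T_s(y_s+r_s\,\cdot)/A_s$ subconverge locally uniformly on the unit ball to a non-zero homogeneous polynomial of degree $m$.
\end{enumerate}
\end{prop}

We fix one such continuation. In the second case we say that $z$ has \emph{order} $m$.

\begin{proof}
Suppose that $\Omega_s=\Omega(0,\ell)$ with $\ell\geq\frac12$, and that
\begin{equation}\label{tiny}
|T_s|\leq\exp(-\lambda^{1/3})\quad\text{on }B(0,\beta/100).
\end{equation}
The function $\log|T_s|$ is plurisubharmonic and nonpositive on the convex set $\Omega_s'$. Each point of $\Omega(0,\ell-s^{-2})$ is joined to $0$ by a Harnack chain of $O(\log s)$ discs in a complex line. So the two-constants theorem gives $\log|T_s|\leq-s^{-C}\lambda^{1/3}$ on that cone. By \eqref{T1}, we have $|a|\leq C\lambda^{-1}$ there, and we take it as $\Omega_{s+1}$. If \eqref{tiny} holds at every step, we obtain Case 1.

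Otherwise let $s_1$ be the first time at which \eqref{tiny} fails, and use the cones of Case 2 afterwards. This choice is allowed. Indeed, \eqref{long} and \eqref{apriori} give $|a|\leq C\lambda^{-1}$ at the real points of $\Omega(y_s,10r_s/\beta)$. The two-constants theorem then gives $|a|\leq\lambda^{-c}$ on $\Omega(y_s,7r_s/\beta)$, which contains $\Omega_{s+1}$ and $B(y_s,r_s)$.

Let $L_s(\ell)$ be the $L^2$-mean of $T_s$ over the sphere of radius $\ell$ around $y_s$ in $\mathbb C^2$. Its square is a power series in $\ell^2$ with nonnegative coefficients, so $\log L_s$ is convex in $\log\ell$. Denote its mean slopes on $[\vartheta r_s,r_s]$ and $[\vartheta^2r_s,\vartheta r_s]$ by $n_s$ and $n_s'$. Then $n_s\geq n_s'\geq0$. We claim that for all $s\geq s_1$,
\begin{equation}\label{ind}
n_s\leq C\lambda_{s_1}^{1/3},\qquad L_s(r_s)\geq\exp\big(-Cs\lambda_{s_1}^{1/3}\big).
\end{equation}
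At $s=s_1$ this follows from convexity, because $L_s(\beta/20)\geq c\exp(-\lambda^{1/3})$ and $L_s(\beta/10)\leq1$.

Assume \eqref{ind} at time $s$ and let $\ell\in[\vartheta^2r_s,\vartheta r_s]$. Convexity gives $L_s(\ell+c\ell/(1+n_s))\leq CL_s(\ell)$. By the Szeg\H{o} formula and the Cauchy estimates,
\[
|T_s|\leq C(1+n_s)L_s(\ell),\qquad\ell|\nabla T_s|\leq C(1+n_s)^2L_s(\ell)\qquad\text{on }B(y_s,\ell+2\varrho_s).
\]
Moreover, $2^{-\lambda}\leq\lambda^{-1}L_s(\ell)$. So \eqref{T2} and $|y_{s+1}-y_s|\leq C\sigma_s$ give
\[
L_{s+1}(\ell)=\big(1+O(\lambda^{-1/2})\big)L_s(\ell),\qquad n_{s+1}=n_s'+O(\lambda^{-1/2}).
\]
These errors are summable, so \eqref{ind} persists. It also follows that $n_s$ and $n_s'$ converge to a common limit $m$, and that $A_s:=L_s(\vartheta r_s)=r_s^{m+o(1)}$.

Any limit of the normalised functions has $L(\vartheta^2)=\vartheta^m$, $L(\vartheta)=1$ and $L(1)\leq\vartheta^{-m}$. This forces equality in the convexity, so the limit is homogeneous of degree $m$, and $m$ is an integer. Finally, \eqref{T1} gives $A_s\leq\tau\lambda^{-c}$. Since $r_s=\tau^{1/2-5\delta}$, we have $m>2$.
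\end{proof}

\subsection{Drifting Sequences}

\begin{prop}[Sequences at Fast Neck Points]\label{fastseq}
Let $z_k\to z$ be drifting. After passing to a subsequence, one of the following holds.
\begin{enumerate}
\item $(M,g,\bar x_k)$ converges to a quotient of $\Cy$, and $S(\bar x_k)\to1$.
\item The point $z$ has an order $m$, the manifolds $(M,S(\bar x_k)g,\bar x_k)$ converge to $\Cy$ or $\R\times\Bry$, and
\[
S(\bar x_k)\leq f(\bar x_k)^{1-2/m+o(1)},
\]
with equality if the limit is $\R\times\Bry$.
\end{enumerate}
\end{prop}

\begin{proof}
For $\tau\geq\rho_k^2$, the centres of $z_k$ and $z$ are $O(\sigma)$ apart. From then on, follow the coordinates $y_s^k$ of the centres of $z_k$. By Lemma \ref{loc}, they move by $O(\sigma)$ in each step.

In Case 1 of Proposition \ref{order}, $z_k$ therefore lies well inside the chart, and \eqref{apriori} gives the first alternative. The same is true in Case 2 if $|y_s^k-y_s|<\vartheta^3r_s$ for all integers $s$ with $\tau\geq\tau_k$. Otherwise let $\bar s=\bar s(k)$ be the first integer at which this inequality fails. Put $d=r_{\bar s}$ and $A=A_{\bar s}=d^{m+o(1)}$. We may assume that the normalised functions $T_{\bar s}$ converge to a polynomial $P$, and that
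\[
(y^k_{\bar s}-y_{\bar s})/d\longrightarrow y_\infty,\qquad0<|y_\infty|\leq\vartheta^2 .
\]

We now continue the chart from time $\bar s$ in a different way. Take $\Omega_{\bar s+1}=\Omega(y_{\bar s},\vartheta^{1/2}d)$, and afterwards reduce the radius by only $C\varrho_s$ in each step. All these cones contain $\Omega(y_{\bar s},\vartheta d)$. Summing \eqref{T2} gives $T_s=T_{\bar s}+o(A)$. So Lemma \ref{cont} applies as long as $\tau\geq CA$, and on this complex domain
\begin{equation}\label{exp}
1/S=\tau+A\,P\big((y-y_{\bar s})/d\big)+o(A)+O(\tau/\lambda).
\end{equation}
Meanwhile the centres move by $o(d)$. If $\tau_k/A\to\infty$, we again obtain the first alternative. So assume that $\tau_k=O(A)$.

\begin{claim}
$P(y_\infty)\neq0$, and hence $\nabla P(y_\infty)\neq0$.
\end{claim}

\begin{proof}
Consider a time $\tau=CA$ with $C$ large and fixed, and rescale lengths by $1/d$. The function $w$ differs by $o(1)$ from its value at time $\lfloor\bar s/2\rfloor$. That value is bounded and holomorphic on a much larger ball, so $w$ is asymptotically constant. Thus the chart collapses to a Euclidean domain.

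By \eqref{F}, the functions $u=(2\sqrt F-2)/d$ satisfy $|\nabla u|\to1$ and $\nabla^2u\to0$ in the rescaled metrics. They subconverge to an affine function $\xi$, and their gradient curves converge to its gradient lines. By \eqref{mean}, $\xi(0)=\xi(y_\infty)=0$. By \eqref{radial}, $\tau S$ varies by $O(d)$ along the gradient curves. So \eqref{exp} shows that $P$ is constant along these lines. Hence $P$ is a non-zero multiple of $\eta^m$, where $\eta$ is the coordinate orthogonal to $\xi$. Since $y_\infty\neq0$, we have $\eta(y_\infty)\neq0$.
\end{proof}

We now use the time variable $\theta=\tau-\tau_k$ of the basepoint $z_k$. Choose $\theta_k=e^{-s_k}$ such that $\theta_k/A\to\infty$ and $\theta_k=d^{m+o(1)}$. Since $A\leq\tau\lambda^{-c}$ at time $\bar s$, the time $s_k$ is much later than $\bar s$, and $\theta_k=o(\rho_k^2)$. Put
\[
\eps_k=\frac A{d\sqrt{\theta_k}}=d^{(m-2)/2+o(1)} .
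\]
For $\theta\asymp\theta_k$, at distance $O(\sqrt\theta)$ from the centres of $z_k$, \eqref{exp} and the Cauchy estimates give
\begin{equation}\label{jets}
\theta S-1=-\frac{\tau_k+AP(y_\infty)+o(A)}\theta,\qquad|\nabla_{\hat y}(\theta S)|\asymp\eps_k,\qquad|\nabla^2_{\hat y}(\theta S)|=o(\eps_k).
\end{equation}
In particular, $E_k(s_k)\geq c\eps_k$ by \eqref{point}.

By \eqref{long} before time $\bar s$, and by the chart estimates afterwards, $E_k\to0$ uniformly for $\theta_k\leq\theta\leq d^2$. At $\theta\asymp d^2$, \eqref{long}, (K1) and $\tau_k=O(A)$ give $E_k\leq d^c$. Choose $\alpha_0\in(-\frac12,0)$ close to $-\frac12$. If $E_k$ did not grow at rate $\alpha_0$ at any of the intermediate times $s_k-j\Lambda_{\alpha_0}$, we would have
\[
E_k(s_k)\leq d^{\,c+(m-2)|\alpha_0|+o(1)}\ll\eps_k .
\]
So it does grow at one of them, and by Lemma \ref{three} this growth persists beyond $s_k$.

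The limit $\dot X$ of $X_k/E_k(s_k)$ therefore contains a mode of nonnegative rate. By \eqref{var} and the last relation in \eqref{jets}, it contains no mode of rate $0$. Its leading rate is thus $\frac12$ or $1$. So for each $\alpha\in(0,\frac12)$, the function $E_k$ grows at rate $\alpha$ at a time $s_k+O(1)$. We have
\[
\theta_k^{-1}\eps_k^{-2}=d^{2-2m+o(1)},\qquad\tau_k\leq d^{m+o(1)} .
\]
Hence Proposition \ref{exit} applies for $\alpha$ close to $\frac12$. Letting $\alpha\nearrow\frac12$ gives
\[
S(z_k)\leq d^{2-2m+o(1)}\leq\tau_k^{-2+2/m+o(1)},
\]
which is the claimed upper bound.

If the limit is $\R\times\Bry$, Proposition \ref{exit} excludes a mode of rate $1$ in $\dot X$. The mode of rate $\frac12$ is then non-zero, so \eqref{jets} gives $E_k(s_k)\asymp\eps_k=o(A/\theta_k)$. The first relation in \eqref{jets} now forces $\tau_k=-AP(y_\infty)+o(A)$. Thus $\tau_k=d^{m+o(1)}$. Letting $\alpha'\searrow\frac12$ in Proposition \ref{exit} gives $S(z_k)\geq d^{2-2m+o(1)}$, and equality follows.
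\end{proof}

\section{Limits along Integral Curves}\label{sec5}

It suffices to prove the four-dimensional results for orientable $M$. Indeed, curvature estimates and convergence of kernels descend from the orientation cover, and $\R\times\Bry$ has no free isometric involution.

Lemma \ref{seq}, Corollary \ref{slowseq} and Proposition \ref{fastseq} together cover all normalised sequences. The shrinkers that occur in them have $S\leq\frac32$. We can therefore summarise these results as follows.

\begin{prop}[Arbitrary Sequences]\label{all}
Let $z_k\to z$ be a normalised sequence. Along a subsequence, $(M,(1+S(\bar x_k))g,\bar x_k)$ converges smoothly and $S(\bar x_k)\leq f(\bar x_k)^{1-c}$ for some $c>0$. If $S(\bar x_k)\geq2$, the limit is a rescaling of $\Cy$ or it is $\R\times\Bry$. In the latter case $z$ is a fast neck point of some order $m\geq3$, and $S(\bar x_k)=f(\bar x_k)^{1-2/m+o(1)}$.
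\end{prop}

Apply this to a sequence that realises $\limsup\log(1+S)/\log f$. We obtain $\kappa\in(0,\frac12]$ such that
\begin{equation}\label{growth}
S\leq C(1+f)^{1-2\kappa}\quad\text{on }M .
\end{equation}
Arguing by contradiction, we also find that $|\Rm|\leq C(1+S(x))$ on the ball of radius $(1+S(x))^{-1/2}$ around any point $x$.

\begin{proof}[Proof of Theorem \ref{thmB}]
By \eqref{growth}, $(\log f\circ\gamma)'=1-O(f^{-2\kappa})$. So $f$ grows exponentially along $\gamma$, the error term is integrable, and $F_0(q)>0$.

Since $f(\gamma(s))\leq C/\tau$, we have $S(q,t)\leq C\tau^{2\kappa-2}$. By two-sided pseudolocality, Lemma \ref{loc} applies at $(q,t)$ with $r=c\tau^{1-\kappa}$. It shows that $\nu^{(q,t)}_{t-r^2}$ lies within $W_1$-distance $Cr$ of $\delta_q$. Summing over such steps and using (K1), we obtain
\begin{equation}\label{cauchy}
d_{W_1}\big(\delta_q,\nu_t^{(q,t')}\big)\leq C\tau^\kappa\qquad\text{for }-1<t<t'<0 .
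\end{equation}
By (K1) again, the kernels based at $(q,t)$ form a Cauchy family at every fixed time. They converge to a final point $z$ with $F(z)=F_0(q)>0$. The blow-up limit is its unique tangent flow $Y_z=\R\times N_q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
If $S$ is bounded along $\gamma$, then \eqref{cauchy} holds with $\kappa=\frac12$. So $q$ stays within $C\sqrt\tau$ of the centres of $z$, and we obtain the first alternative.

For the unbounded case, consider the scale-invariant function
\[
\chi=\frac{\partial_tS}{S^2}=\frac{\Delta S+2|\Ric|^2}{S^2}.
\]
It equals $1$ on $\Cy$. On $\Bry$ it has a non-degenerate zero at the tip, is positive elsewhere, and tends to $1$ at infinity. Under the Bryant flow every point moves towards the tip. Hence, for small $\eps>0$, we have $\partial_t\chi<0$ wherever $\chi=\eps$ on $\R\times\Bry$.

Fix such an $\eps$. Outside a large sublevel set of $f$, Proposition \ref{all} gives two implications at points with $S\geq2$. If $\chi=\eps$, then $\partial_t\chi<0$. If $\chi\leq\eps$, then $S\geq3$. Outside this sublevel set, the region
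\[
\mathcal K_\eps=\{S\geq2,\ \chi\leq\eps\}
\]
is therefore invariant under the forward flow of $\nabla f$.

Along any integral curve we have $dS/ds=\chi S^2-S$. As long as $\chi\geq\eps$ and $S\geq2/\eps$, this is at least $\eps S^2/2$, which would make $S$ infinite within unit time. So a curve that starts far out with $S\geq2/\eps$ enters $\mathcal K_\eps$ within unit time, and $S$ increases until it does.

If $S$ is unbounded along $\gamma$, it follows that $\gamma$ eventually stays in $\mathcal K_\eps$, for every small $\eps$. By Proposition \ref{all}, $(M,S(\gamma(s))g,\gamma(s))$ converges to $\R\times\Bry$, based at a tip.

Shift the parameter of $\gamma$ so that $F_0(q)=1$. The normalised point belonging to $\gamma(s)$ is then the image of $(q,t)$ under a self-similarity that tends to the identity. So all normalised sequences along $\gamma$ converge to the same final point $z$. By Proposition \ref{all}, it is a neck point of some order $m\geq3$, and $S=f^{1-2/m+o(1)}$ along the whole curve. Since $f\sim d(p,\cdot)^2/4$, this is the second alternative.
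\end{proof}

\begin{proof}[Proof of Corollary \ref{corD}]
Suppose that the curvature is unbounded. Then $S$ is unbounded, because $|\Rm|\leq C(1+S)$. By \eqref{growth}, integral curves that start far out go to infinity. By the preceding proof, one of them stays in $\mathcal K_\eps$. Along it $S\geq2$, so it is of the second type. The converse is clear.

In the unbounded case we thus have $L=\limsup\log(1+S)/\log f\geq\frac13$. Take a sequence that realises $L$, and move each of its points along its integral curve into $\mathcal K_\eps$. This does not decrease $S$, and it changes $f$ by a bounded factor. The new sequence still realises $L$, and its limit is $\R\times\Bry$. Proposition \ref{all} gives $L=1-2/m$.
\end{proof}

\appendix
\section{Complements on Almost Cylindrical Regions}

\begin{lemma}[Continuation of Holomorphic Charts]\label{step}
There is $\beta\in(0,1)$ with the following properties.
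\begin{enumerate}
\item For each $\eps>0$ there are $\eps',L>0$ such that the following holds. A chart that is holomorphic on $\Omega(y_0,\ell)$ during $[s-1,s]$, with $\|h\|_s\leq\eps'$, continues to time $s+1$. The continuation is holomorphic on $\Omega(y_0,\ell-L\sigma_s)$, with $\|h\|_{s+1}\leq\eps$.
\item If rescalings of the flow converge smoothly to a quotient of $\Cy$ for all $s\in\R$, then they have charts that are holomorphic in $y$, with $h\to0$ in $C^\infty_{\mathrm{loc}}(\Sp^2\times\mathbb C^2\times\R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Rescale so that $\sigma_s=1$. We first continue the chart on the real domain. By interior estimates, all derivatives of $h$ are small at time $s$. By pseudolocality and uniqueness, $\Psi_s^*g$ stays smoothly close to $\bar g$ during $[s,s+1]$, away from a bounded margin. Glue it to $\bar g$ with a cut-off function, and solve the harmonic map heat flow from the glued metrics to $\bar g$, starting at the identity. The solution exists for unit time and stays smoothly close to the identity. Composing $\Psi_s$ with its inverse continues the chart. The new $h$ is as small as we wish if $\eps'$ is small and the margin is large.

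We use two facts about complex-valued solutions of \eqref{DT} over real discs, with $C^3$-norm at most a small constant $\eps_*$. Their real and imaginary parts solve an analytic, strongly parabolic system.
\begin{enumerate}
\item[(a)] A solution over the unit disc during $[s'-\frac12,s']$ extends holomorphically, at time $s'$, to a complex ball of fixed radius $2c_0$, with uniform bounds \cite{Fr}. By Vitali's theorem, its derivatives on the ball of radius $c_0$ tend to zero with its $L^2$-norm.
\item[(b)] Consider a solution over a disc of radius $R$ during $[s-\frac12,s+1]$ that is $O(\eps')$ up to time $s$. Its $L^2$-norm over the unit disc is at most $C(\eps'+R^{-1})$. This is the energy estimate with weight $e^{-|y|}$ and a cut-off function.
\end{enumerate}
Let $\Omega$ be the double cone reduced by a bounded margin, and put $\Omega^H=\Omega\cap\{|\operatorname{Im}y|<H\}$. Suppose that $h$ extends to $\Omega^H$ up to time $s+1$, with $C^3$-norm at most $\eps_*$. By (a), this holds for small $H$. By analytic continuation, the extension solves \eqref{DT} on each plane $\operatorname{Im}y=\mathrm{const}$.

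Given $y$ in the closure of $\Omega^H$, move its imaginary part towards $0$ by $\min\{c_0/2,|\operatorname{Im}y|\}$, and call the result $y'$. If $y'$ is real, then $h$ is small near $y'$ by the first paragraph. Otherwise the horizontal disc of radius $c_0/(2\beta)$ around $y'$ lies in $\Omega^H$, and (b) gives the $L^2$-bound $C(\eps'+\beta)$ near $y'$. For small $\beta$ and $\eps'$, fact (a) extends $h$ to $B(y',c_0)$ with norm at most $\eps_*/2$. These extensions agree by convexity and the identity theorem. So $H$ can be increased by a fixed amount, and $h$ extends to all of $\Omega$.

At distance $R$ from $\partial\Omega$, apply (b) and (a) once more. For large $R$ and small $\eps'$, they give $\|h\|_{s+1}\leq\eps$. This proves Point 1.

For Point 2, the construction in the first paragraph gives real charts with $h\to0$. Apply (a) at a very early time. It gives holomorphy and smallness for $|\operatorname{Im}y|<H$, with $H$ as large as we wish. The argument above also works within $\{|\operatorname{Im}y|<H\}$, and finitely many steps reach any given time.
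\end{proof}

\begin{lemma}[Quantitative Cartan Theorem]\label{cartan}
Let $g_k\to\bar g$ smoothly on $\Sp^2\times B(0,R+1)$ at a fixed time. Suppose that $X[g_k]$ and all its derivatives are $O(\eps_k)$, where $\eps_k\to0$. Then there are embeddings $\phi_k\to\mathrm{id}$ such that $\phi_k^*g_k-\bar g=O(\eps_k)$ in every $C^j(\Sp^2\times B(0,R))$.
\end{lemma}

\begin{proof}
Fix a finite good cover by small balls. At the centre of each ball choose a frame in which the curvature is $O(\eps_k)$-close to that of $\bar g$. Since $\nabla\Rm=O(\eps_k)$, this remains true in the radially parallel frame. By the Jacobi equation, the exponential maps identify the ball with a ball in $\Cy$, isometrically up to $O(\eps_k)$.

On overlaps, these maps differ by isometries of $\Cy$ up to $O(\eps_k)$. The isometries satisfy the cocycle condition up to $O(\eps_k)$. Normalise them to be trivial along a spanning tree of the nerve. The nerve is simply connected, so they are then all $O(\eps_k)$-close to the identity. A partition of unity patches the local maps together. After composing with an isometry of $\Cy$, the inverse of the resulting map is $\phi_k$.
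\end{proof}

\end{document}
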